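# Piecewise Möbius covariance implies diffeomorphism covariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Weiner's conjecture that a piecewise Möbius covariant net on the circle is diffeomorphism covariant. No regularity of the net, and no continuity of the piecewise Möbius symmetry, is needed. It follows that every completely rational Möbius covariant net is diffeomorphism covariant, and so is the dual net of every conformal net. We characterize diffeomorphism covariance of a strongly additive net by the existence of one nonzero intertwiner. Finally, we show that for every $c>1$ the dual of the Virasoro net $\mathrm{Vir}_c$ is the $U(1)$-current net.

## 1. Introduction

A *net* is a local Möbius covariant net $(\mathcal A,U,\Omega)$ of von Neumann algebras on $S^1=\mathbb R\cup\{\infty\}$, with positive energy and unique vacuum, on a separable Hilbert space $\mathcal H$ [W, §2.1]. We write $\omega=\langle\Omega,\cdot\,\Omega\rangle$, and $I'$ for the interior of the complement of an interval $I$. Translations are implemented by $T(t)=e^{itP}$, and the dilation $x\mapsto\lambda x$ by $D(\lambda)$.

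A net is *regular* if, after removing any finitely many points from $S^1$, the algebras of the remaining intervals generate $B(\mathcal H)$. Strongly additive nets are regular. A net is *completely rational* if it is split, strongly additive and has finite $\mu$-index [KLM]. The *dual net* $\mathcal A^d$ is the unique strongly additive net with the same vacuum, half-line algebras, translations and dilations as $\mathcal A$ [GLW].

Let $\Gamma$ be a group of homeomorphisms of $S^1$ containing the Möbius group. A *local representation* of $\Gamma$ is a homomorphism $U:\Gamma\to PU(\mathcal H)$ that extends the Möbius representation and satisfies
$$\gamma|_{I'}=\mathrm{id}\ \Longrightarrow\ U(\gamma)\in\mathcal A(I).$$
No continuity is included in this definition. The net is *conformal*, or diffeomorphism covariant, if $\mathrm{Diff}^+(S^1)$ has a strongly continuous local representation.

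Let $G$ be the group of $C^1$ diffeomorphisms of $S^1$ that are piecewise Möbius with finitely many pieces. Weiner calls a net *piecewise Möbius covariant* if $G$ has a covariant local representation that is continuous on certain one-parameter subgroups.

### Previous results

Let a point divide an interval $I$ into $I_1$ and $I_2$. Consider the following condition.

**(M)** There is a continuous one-parameter automorphism group $\alpha$ of $\mathcal A(I)$, preserving $\mathcal A(I_1)$ and $\mathcal A(I_2)$, such that $t\mapsto\alpha_{(-1)^kt}|_{\mathcal A(I_k)}$ is a modular group for $k=1,2$.

Operator-valued weights below are normal, faithful and semifinite. Weiner's existence theorems are as follows.

**Theorem W** ([W, 4.2.6 and 4.3.1–4.3.3]).

1. A regular net is piecewise Möbius covariant if and only if (M) holds. A strongly additive net is so if and only if there is an operator-valued weight from $\mathcal A(I)$ to $\mathcal A(I_1)$.
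2. A conformal net satisfies (M), and its dual net is piecewise Möbius covariant.
3. A split regular net whose two-interval inclusions admit operator-valued weights is piecewise Möbius covariant. This includes every completely rational net.

Weiner conjectured that piecewise Möbius covariance implies diffeomorphism covariance, and in particular that complete rationality does [W, Chapter 4 and the remark after Theorem 6.1.3]. To my knowledge, Theorem W has remained the best general existence result. Related work starts from diffeomorphism covariance and deduces its uniqueness [CW, W], the split property [MTW], or extensions to less smooth maps [CDIT, DIT]. Whether the dual of $\mathrm{Vir}_c$, $c>1$, is conformal is posed as an open problem in [W, §2.5] and [T, §3.2]. The first source also asks whether this dual is split, and whether it is a known net.

### New results

**Theorem A.** If $G$ has a local representation, then the net is conformal. In particular, every piecewise Möbius covariant net is conformal.

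**Theorem B.**

1. A regular net is conformal if and only if (M) holds.
2. Every completely rational net is conformal. So is every net as in Theorem W(3).
3. The dual net of a conformal net is conformal.
4. For an arbitrary net $\mathcal A$, the following are equivalent:
   - (a) $\mathcal A^d$ is conformal;
   - (b) there is an operator-valued weight from $\mathcal A(0,\infty)$ to $\mathcal A(1,\infty)$;
   - (c) $\mathcal A(0,\infty)\cap T(t)\mathcal A(-\infty,b)\neq\{0\}$ for some $t\ne0$ and $b\in\mathbb R$.

By [MTW], all the conformal nets obtained here are also split.

**Theorem C.** For every $c>1$, the dual net of $\mathrm{Vir}_c$ is isomorphic to the $U(1)$-current net.

The main step is an a priori estimate that uses no stress-energy tensor. An operator as in (c) acts trivially on one half-line and translates another. Modular theory forces it to create very little at low momentum. Averaging its rescaled translates then shows that a break of strength $a$ in a piecewise Möbius map disturbs the vacuum by $O(|a|)$. This linear bound lets us pass to limits of piecewise Möbius interpolants.

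## 2. Preliminaries

We use the standard consequences of the axioms, collected in [W, Chapter 2]: the Reeh–Schlieder and Bisognano–Wichmann properties, Haag duality, factoriality, and inner and outer continuity. Also $P\ge0$ and $\ker P=\mathbb C\Omega$. The modular objects of $(\mathcal A(0,\infty),\Omega)$ satisfy
$$\Delta^{is}=D(e^{-2\pi s}),\qquad JT(t)J=T(-t).$$
Put $H(I)=\overline{\mathcal A(I)_{sa}\Omega}$. This is the fixed space of the Tomita operator of $\mathcal A(I)$, and the symplectic complement of $H(I')$.

The Möbius representation decomposes as $\mathcal H=\mathbb C\Omega\oplus\bigoplus_{h\ge1}\mathcal H_h$, where $\mathcal H_h$ is the isotypic component of lowest weight $h$. Constants $C$ may change from line to line and may depend on the net and the given representation.

The first lemma is a form of the conformal cluster theorem of Fredenhagen and Jörß [FJ], proved by their method.

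**Lemma 2.1.**

(a) If $I,L$ have disjoint closures, there is $q<1$ such that $|\langle\xi,\eta\rangle|\le q\|\xi\|\|\eta\|$ for all $\xi\in H(I)$ and $\eta\in H(L)$ orthogonal to $\Omega$. Consequently, for $u\in\mathcal A(I)$ and $v\in\mathcal A(L)$,
$$\|(u-\omega(u))\Omega\|\le C\big(\|(u-v)\Omega\|+\|(u-v)^*\Omega\|\big).\tag{1}$$

(b) If $I\subset\mathbb R$ is bounded and $\xi\in H(I)\cap\bigoplus_{h\ge2}\mathcal H_h$, then $\langle\xi,T(t)\xi\rangle=O(t^{-4})$ as $t\to\infty$.

*Proof.* (a) The function $f(z)=\langle\xi,z^{L_0}\eta\rangle$ is holomorphic in the unit disc and continuous on its closure. It vanishes at $0$ and is bounded by $\|\xi\|\|\eta\|$. By locality it is real on an arc around $1$ that depends only on $I$ and $L$. Reflection extends it, with the same bound, to the Riemann sphere minus the complementary arc. The Schwarz lemma on this simply connected domain gives $q$.

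For self-adjoint $a\in\mathcal A(I)$ and $b\in\mathcal A(L)$, projecting onto $\Omega^\perp$ now gives
$$\|(a-b)\Omega\|^2\ge(1-q^2)\|(a-\omega(a))\Omega\|^2.$$
Apply this to real and imaginary parts to obtain (1).

(b) The Möbius map $m(x)=x/(t-x)$ sends $I$ and $I+t$ into antipodal arcs of length $O(1/t)$. Form $f$ from the vectors $U(m)\xi$ and $U(m)T(t)\xi$. It is holomorphic and bounded by $\|\xi\|^2$ on $|z+1|\ge C/t$, with zeros of order at least two at $0$ and $\infty$. The maximum principle for $f(z)(z+1)^4/z^2$ gives $f(1)=O(t^{-4})$. ∎

**Lemma 2.2 (interpolation).** Let $x_0<x_1$, $y_0<y_1$ and $d_0,d_1>0$. There is a unique increasing $C^1$ map $\beta:[x_0,x_1]\to[y_0,y_1]$ that is Möbius on each half of $[x_0,x_1]$ and satisfies $\beta(x_i)=y_i$ and $\beta'(x_i)=d_i$. Its two pieces depend smoothly on the data.

*Proof.* An increasing Möbius map between two compact intervals, with prescribed endpoint derivatives, exists exactly when the product of those derivatives is the square of the secant slope. It is then unique. With $h=x_1-x_0$, the value $y$ and derivative $d$ at the midpoint must therefore satisfy
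$$\sqrt{d_0d}=2(y-y_0)/h,\qquad \sqrt{d_1d}=2(y_1-y)/h.$$
Adding the equations determines $d>0$, and then $y\in(y_0,y_1)$, as smooth functions of the data. ∎

We call $\beta$ the *interpolant*. By uniqueness, interpolation commutes with affine changes of the source and Möbius changes of the target.

Let $\mathcal D$ be the set of orientation-preserving $C^1$ diffeomorphisms $\gamma$ such that, in the angular coordinate, $\gamma'$ is Lipschitz and $\gamma''$ has bounded variation. Write $\gamma_n\Rightarrow\gamma$ if $\gamma_n\to\gamma$ in $C^1$ and $\sup_n\operatorname{Var}\gamma_n''<\infty$. We have $\|\gamma''\|_\infty\le\operatorname{Var}\gamma''$ and
$$(\gamma\eta)''=(\gamma''\circ\eta)\,\eta'^2+(\gamma'\circ\eta)\,\eta'',\qquad(\gamma^{-1})''=-(\gamma''/\gamma'^3)\circ\gamma^{-1}.$$
Hence $\mathcal D$ is a group, and products and inverses respect $\Rightarrow$. It contains $G$ and $\mathrm{Diff}^+(S^1)$. For maps supported in $[0,1]$, meaning equal to the identity outside it, we may use the real coordinate instead of the angle.

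**Lemma 2.3.** A local representation of $G$ or $\mathcal D$ is covariant: $U(\gamma)\mathcal A(I)U(\gamma)^*=\mathcal A(\gamma I)$.

*Proof.* We follow [W, §3.3]. After composing with a Möbius map, assume $\gamma I=I$. Given an interval $K\supset\bar I$, interpolation provides $\tilde\gamma$ in the group that equals $\gamma$ on $I$ and the identity on $K'$. By locality,
$$\operatorname{Ad}U(\gamma)(\mathcal A(I))=\operatorname{Ad}U(\tilde\gamma)(\mathcal A(I))\subset\mathcal A(K).$$
Intersect over $K$, and apply the same argument to $\gamma^{-1}$. ∎

## 3. Translating a half-line

The following lemma holds in every net.

**Lemma 3.1 (low-momentum estimate).** Suppose $Y\in\mathcal A(0,\infty)$ and $T(-t)Y\in\mathcal A(-\infty,b)$. There is a constant $C_Y$ such that
$$\|1_{(0,r]}(P)Y\Omega\|+\|1_{(0,r]}(P)Y^*\Omega\|\le C_Y\,r\qquad(r>0).$$

*Proof.* The operator $Y^*$ satisfies the same hypothesis with $(t,b)$ replaced by $(-t,b+t)$. So it suffices to treat $Y$, and we may assume $r\le1$.

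The operator $Z=T(-b-t)YT(b)$ lies in $\mathcal A(-\infty,0)=\mathcal A(0,\infty)'$. Therefore
$$J\Delta^{-1/2}Z\Omega=Z^*\Omega=T(-b)Y^*\Omega=T(-b)J\Delta^{1/2}Y\Omega.$$
For $\xi=Y\Omega-\omega(Y)\Omega$ this gives
$$\Delta^{-1/2}T(-b-t)\xi=T(b)\Delta^{1/2}\xi.\tag{2}$$

Apply the Stone–von Neumann theorem to $\log P$ and the dilations. It identifies $\Omega^\perp$ with $L^2(\mathbb R_+,dp/p;\mathcal K)$ for a Hilbert space $\mathcal K$, in such a way that
$$(T(s)\varphi)(p)=e^{isp}\varphi(p),\qquad(D(\lambda)\varphi)(p)=\varphi(\lambda p).$$
By the Paley–Wiener theorem in the variable $\log p$, a vector $\varphi\in\operatorname{dom}\Delta^{\pm1/2}$ extends holomorphically to the upper, respectively lower, half-plane. The map $\theta\mapsto\varphi(e^{\pm i\theta}\,\cdot)$ is continuous from $[0,\pi]$ into $L^2$, and $(\Delta^{\pm1/2}\varphi)(p)=\varphi(e^{\pm i\pi}p)$.

Let $\xi_+$ be the extension of $\xi$ to the upper half-plane. Let $\chi$ be the extension of $T(-b-t)\xi$ to the lower half-plane, and set $\xi_-(z)=e^{i(b+t)z}\chi(z)$. The boundary values of $\xi_\pm$ agree on the positive axis. On the negative axis, (2) says
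$$\xi_-(z)=e^{itz}\xi_+(z).$$

For the principal logarithm, the upper boundary value of $\exp(\frac t{2\pi}z\log z)$ on the negative axis is $e^{itz}$ times the lower one. Hence
$$F(z)=\exp\Big(\frac t{2\pi}z\log z\Big)\,\xi_\pm(z)$$
has matching $L^2_{\rm loc}$ boundary values on $\mathbb R\setminus\{0\}$. By Morera's theorem, $F$ is holomorphic on $\mathbb C\setminus\{0\}$.

All the exponential factors are bounded above and below on $0<|z|\le1$. Thus
$$\int_{-\pi}^{\pi}\int_0^1\|F(pe^{i\theta})\|^2\,\frac{dp}p\,d\theta<\infty.$$
If $F=\sum_nF_nz^n$ is the Laurent expansion, this integral equals $2\pi\sum_n\|F_n\|^2\int_0^1p^{2n-1}dp$. So $F_n=0$ for $n\le0$. It follows that $\|\xi(p)\|\le Cp$ for almost every $p\le1$, and therefore $\int_0^r\|\xi(p)\|^2\,dp/p\le Cr^2$. ∎

From here to the end of Section 5, fix a local representation $U$ of $G$. For a bounded operator $X$, an interval $I$ and $\gamma\in G$, put
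$$\nu(X)=\|X\Omega-\Omega\|+\|X^*\Omega-\Omega\|,$$
$$d_I(\gamma)=\inf\{\nu(X):X\in U(\gamma)\mathcal A(I'),\ \|X\|\le1\}.$$
By locality, $d_I(\gamma)$ depends only on $\gamma|_I$. It increases with $I$ and vanishes on Möbius maps. For contractions, $\nu(X_1X_2)\le\nu(X_1)+\nu(X_2)$. Together with Lemma 2.3, this gives
$$d_I(\gamma\eta)\le d_{\eta I}(\gamma)+d_I(\eta).\tag{3}$$

Let $L=(-\frac14,\frac14)$. For $|a|<\frac1{16}$, use Lemma 2.2 to choose $\eta_a\in G$ with $\eta_a(x)=x$ for $x\le-\frac14$ and $\eta_a(x)=x+a$ for $x\ge\frac14$. Such a map is $C^1$ at $\infty$, because every translation has derivative $1$ there.

**Proposition 3.2.** $d_{L'}(\eta_a)\le C|a|$.

*Proof.* Write $a=\pm\varepsilon$ with $\varepsilon>0$. For each sign, fix $\vartheta\in G$ equal to $x$ for $x\le0$ and to $x\pm1$ for $x\ge2$. Let $u$ represent $U(\vartheta)$. By Reeh–Schlieder there is $w\in\mathcal A(0,2)$ with $\omega(uw)=1$. By locality, $Y=uw$ satisfies the hypothesis of Lemma 3.1 with $t=\pm1$ and $b=2$.

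Fix $\rho\in C_c^\infty(-\frac18,\frac18)$ with $\rho\ge0$ and $\int\rho=1$. Define the weak integral
$$Y_\varepsilon=\int\rho(y)\operatorname{Ad}\big(T(y)D(\varepsilon)\big)(Y)\,dy.$$
The conjugate of $\vartheta$ by $x\mapsto y+\varepsilon x$ agrees with $\eta_a$ on $L'$. The corresponding conjugate of $w$ lies in $\mathcal A(L)$. Hence
$$Y_\varepsilon\in U(\eta_a)\mathcal A(L),\qquad\|Y_\varepsilon\|\le\|Y\|.$$

Let $\mu$ be the spectral measure of $P$ in the vector $Y\Omega-\Omega$, and put $\hat\rho(p)=\int\rho(y)e^{ipy}dy$. Lemma 3.1 gives $\mu([0,r])\le Cr^2$. Since $|\hat\rho(p)|^2\le C(1+p)^{-3}$ for $p\ge 0$,
$$\|Y_\varepsilon\Omega-\Omega\|^2=\int|\hat\rho(p/\varepsilon)|^2d\mu(p)\le C\int_0^\infty\frac{\mu([0,\varepsilon s])}{(1+s)^4}\,ds\le C\varepsilon^2.$$
The same estimate holds for $Y_\varepsilon^*$. Thus $\nu(Y_\varepsilon)\le C\varepsilon$.

It remains to replace $Y_\varepsilon$ by a contraction. Let $Y_\varepsilon=V|Y_\varepsilon|$ be the polar decomposition. Then $V\in U(\eta_a)\mathcal A(L)$. Using $|1-s|\le|1-s^2|$ for $s\ge0$, we get
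$$\|(V-Y_\varepsilon)\Omega\|\le\|(1-Y_\varepsilon^*Y_\varepsilon)\Omega\|\le(1+\|Y\|)\,\nu(Y_\varepsilon).$$
The same argument applies to $Y_\varepsilon^*=V^*|Y_\varepsilon^*|$. Hence $\nu(V)\le C\varepsilon$. ∎

## 4. A bound in terms of the Schwarzian derivative

For $\gamma\in G$ put
$$\ell(\gamma)=\min_{|\lambda|=1}\|U(\gamma)\Omega-\lambda\Omega\|.$$
This function is bounded by $2$, subadditive, and invariant under multiplication by Möbius maps on either side.

For a $C^1$ piecewise Möbius map, define
$$\sigma_\gamma(y)=\frac{\gamma''(y+)-\gamma''(y-)}{2\gamma'(y)},\qquad\|\sigma_\gamma\|_1=\sum_y|\sigma_\gamma(y)|.$$
Up to a factor $2$, these are the atoms and the total mass of its Schwarzian derivative. The chain rule gives
$$\sigma_{\gamma\eta}=(\sigma_\gamma\circ\eta)\,\eta'+\sigma_\eta.\tag{4}$$
In particular, $\sigma$ is unchanged by a Möbius change of the target. A Möbius map is determined by its $2$-jet. So a $C^1$ piecewise Möbius map on an interval is determined by its first piece and by $\sigma$.

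The map with a single break of strength $a$ at $y$ is
$$k_{y,a}(x)=\begin{cases}x,&x\le y,\\[1mm] y+\dfrac{x-y}{1-a(x-y)},&x\ge y.\end{cases}$$

**Lemma 4.1.** Let $0\le y_1<\dots<y_r\le1$ and $\delta=\sum_j|a_j|\le\frac1{30}$. Put $k_j=k_{y_j,a_j}$. Every partial composition $k_j\cdots k_r$ maps $[-2,2]$ into $(-3,3)$. On $[-2,2]$, the map $g=k_1\cdots k_r$ has $\sigma_g(y_j)=a_j$, has no other breaks, and satisfies
$$|g-\mathrm{id}|\le10\delta,\qquad|\log g'|+|g''|\le C\delta,$$
with $C$ independent of $r$.

*Proof.* On $[-3,3]$ we have $|k_j-\mathrm{id}|\le10|a_j|$ and $|\log k_j'|+|k_j''/k_j'|\le C|a_j|$. Summing the displacements controls the partial compositions. Summing the logarithms controls their derivatives. Differentiating the resulting sum for $\log g'$ bounds $g''/g'$.

Near $y_j$, the factors of larger index are the identity. The factor $k_j$ fixes $y_j$ with derivative $1$. Each factor of smaller index is evaluated strictly to the right of its break. Thus (4) gives $\sigma_g(y_j)=a_j$. At any other point, no factor is evaluated at its break. ∎

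**Proposition 4.2.** If $\gamma\in G$ is supported in $[0,1]$, then $\ell(\gamma)\le C\|\sigma_\gamma\|_1$.

*Proof.* Since $\ell\le2$, we may assume $\delta=\|\sigma_\gamma\|_1\le\frac1{30}$.

Let $y\in[0,1]$ and $|a|\le\frac1{30}$. The Möbius map $m(x)=-1/(x-y)$ sends $(-3,3)$ into $L'$. On $L'$ we have $mk_{y,a}m^{-1}=\tau_a\eta_{-a}$, where $\tau_a(x)=x+a$. So
$$\tilde k_{y,a}=m^{-1}\tau_a\eta_{-a}m\in G$$
agrees with $k_{y,a}$ on $(-3,3)$. Proposition 3.2 and (3) give $d_{(-3,3)}(\tilde k_{y,a})\le C|a|$, uniformly in $y$.

Let $y_1<\dots<y_r$ be the breaks of $\gamma$, and put $a_j=\sigma_\gamma(y_j)$. By Lemma 4.1, $\gamma$ agrees on $I=(-2,2)$ with $\tilde k_{y_1,a_1}\cdots\tilde k_{y_r,a_r}$. Hence $d_I(\gamma)\le C\delta$ by (3).

Let $u\in\mathcal A(0,1)$ represent $U(\gamma)$, and let $w\in\mathcal A(I')$. Since $u$ is unitary and commutes with $w$ and $w^*$,
$$\nu(uw)=\|(u^*-w)\Omega\|+\|(u-w^*)\Omega\|.$$
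Apply (1) with $v=w^*$ and take the infimum over contractions $w$. This yields $\|(u-\omega(u))\Omega\|\le C\delta$. Finally,
$$\ell(\gamma)^2=2-2|\omega(u)|\le2\|(u-\omega(u))\Omega\|^2.\qquad∎$$

## 5. Proof of Theorem A

We first record a way to split maps into localized factors. Divide $S^1$ into four consecutive closed arcs $K_1,\dots,K_4$, with $\infty$ inside $K_3$. Suppose $\gamma\in\mathcal D$ and $\gamma K_1\cap K_3=\emptyset$. Define $\gamma^{(1)}$ to be $\gamma$ on $K_1$, the identity on $K_3$, and the interpolant on $K_2$ and $K_4$. Then
$$\gamma=\gamma^{(1)}\gamma^{(2)},\qquad\gamma^{(1)}|_{K_3}=\mathrm{id},\qquad\gamma^{(2)}|_{K_1}=\mathrm{id}.\tag{5}$$
If $\gamma\in G$, both factors lie in $G$. If $\gamma_n\Rightarrow\mathrm{id}$, then (5) applies for large $n$, and $\gamma_n^{(i)}\Rightarrow\mathrm{id}$ by Lemma 2.2. A fixed Möbius conjugation moves the support of each factor into $[0,1]$.

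For $\gamma$ supported in $[0,1]$ and $h=1/N$, let $\beta_h\gamma\in G$ be obtained by replacing $\gamma$ with its interpolant on each cell $[jh,(j+1)h]$. It is again supported in $[0,1]$.

**Proposition 5.1 (automatic continuity).** If $\gamma_n\in G$ and $\gamma_n\Rightarrow\mathrm{id}$, then $U(\gamma_n)\to1$ in $PU(\mathcal H)$.

*Proof.* By (5), we may assume that all $\gamma_n$ are supported in $[0,1]$. Then $M=\sup_n\|\sigma_{\gamma_n}\|_1$ is finite. We claim that every $\gamma\in G$ supported in $[0,1]$ satisfies
$$\ell\big((\beta_h\gamma)^{-1}\gamma\big)\le Ch\|\sigma_\gamma\|_1.\tag{6}$$

The map $(\beta_h\gamma)^{-1}\gamma$ fixes every point $jh$ with derivative $1$. It is therefore a product of maps $\psi_Q\in G$, each supported in one cell $Q=[x,x+h]$. Put
$$\delta_Q=h\sum_{y\in\operatorname{int}Q}|\sigma_\gamma(y)|.$$
To prove (6), it suffices to show $\ell(\psi_Q)\le C\delta_Q$. We may assume $\delta_Q\le\frac1{30}$.

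Choose a Möbius map $m$ such that $g(s)=m(\gamma(x+hs))$, $0\le s\le1$, is the identity near $s=0$. By (4), the interior breaks of $g$ have total strength $\delta_Q$, so Lemma 4.1 applies to $g$. By Lemma 2.2, the interpolant $b$ of $g$ on $[0,1]$ also satisfies $|\log b'|+|b''|\le C\delta_Q$.

Let $\psi$ be $b^{-1}g$, extended by the identity. It is an affine conjugate of $\psi_Q$. Its interior breaks have total strength at most $C\delta_Q$, by (4) applied to $g=b\psi$. The same bound holds for its two endpoint breaks, because $|\psi''|\le C\delta_Q$. Proposition 4.2 gives $\ell(\psi_Q)=\ell(\psi)\le C\delta_Q$. This proves (6).

For fixed $h$, the finitely many Möbius pieces of $\beta_h\gamma_n$ tend to the identity. Hence $\ell(\beta_h\gamma_n)\to0$ by Proposition 4.2. Now (6) gives $\limsup_n\ell(\gamma_n)\le ChM$ for every $h$, so $\ell(\gamma_n)\to0$.

Choose representatives $u_n\in\mathcal A(0,1)$ of $U(\gamma_n)$ with $u_n\Omega\to\Omega$. Then $u_nx\Omega\to x\Omega$ for all $x\in\mathcal A(0,1)'$. These vectors are dense, so $u_n\to1$ strongly. ∎

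**Lemma 5.2.** Let $\gamma\in\mathcal D$ be supported in $[0,1]$. For $h\le h_0$,
$$\|\beta_h\gamma-\gamma\|_{C^1}\le Ch,\qquad\operatorname{Var}(\beta_h\gamma)''\le C.$$
Here $C$ and $h_0$ depend only on upper bounds for $\|\log\gamma'\|_\infty$ and $\operatorname{Var}\gamma''$.

*Proof.* Write $\beta=\beta_h\gamma$. On a cell $Q=[x,x+h]$, put $v_Q=h+\operatorname{Var}_{\operatorname{int}Q}\gamma''$. Then $\sum_Qv_Q\le C$.

Let $m$ be the Möbius map with the same right $2$-jet as $\gamma$ at $x$. These maps $m$ range over a relatively compact set. For small $h$, the map $f=m^{-1}\gamma$ therefore satisfies
$$f(x)=x,\qquad f'(x)=1,\qquad f''(x+)=0,\qquad\operatorname{Var}_{\operatorname{int}Q}f''\le Cv_Q.$$
So $s\mapsto(f(x+hs)-x)/h$ differs from the identity on $[0,1]$ by at most $Chv_Q$, together with its first two derivatives. By Lemma 2.2, the same holds for its interpolant. Undoing the rescaling and composing with $m$ gives
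$$|\beta'-\gamma'|\le Chv_Q,\qquad|\beta''-\gamma''|\le Cv_Q\qquad\text{on }Q.$$

This proves the $C^1$ estimate. It also bounds $\beta''$, and bounds the sum of the absolute jumps of $\beta''$ by $\operatorname{Var}\gamma''+C\sum_Qv_Q$. Between jumps, $\beta'''=3\beta''^2/(2\beta')$ is uniformly bounded. ∎

**Proof of Theorem A.** Let $\gamma\in\mathcal D$. After multiplication by a Möbius map it preserves $K_1$, so (5) applies. Lemma 5.2 then provides $\gamma_n\in G$ with $\gamma_n\Rightarrow\gamma$.

*Existence of the limit.* For any index sequences $n_k,m_k\to\infty$ we have $\gamma_{n_k}^{-1}\gamma_{m_k}\Rightarrow\mathrm{id}$. By Proposition 5.1, the rays of $U(\gamma_n)\Omega$ form a Cauchy sequence. Choose representatives $u_n$ for which $u_n\Omega$ converges.

The same proposition gives phases $\lambda_k$ with $\lambda_ku_{n_k}^*u_{m_k}\to1$ strongly. Evaluating on $\Omega$ shows $\lambda_k\to1$. Hence $u_n$ converges strongly to an isometry $u$.

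The same argument for $\gamma_n^{-1}$ gives phases $\mu_n$ such that $\mu_nu_n^*$ converges strongly to an isometry $v$. Then $uv=\lim\mu_n1$ is a nonzero scalar, so $u$ is unitary. Define $U(\gamma)$ to be its class in $PU(\mathcal H)$.

*Algebraic properties.* Interleaving two approximating sequences shows that $U(\gamma)$ is well defined. Constant sequences show that it extends the given representation of $G$. Products of approximating sequences show that $U$ is a homomorphism on $\mathcal D$.

If $\gamma$ is supported in $[0,1]$, so is every $\beta_h\gamma$. Hence $U(\gamma)\in\mathcal A(0,1)$. By Möbius conjugation, $U$ is a local representation of $\mathcal D$. It is covariant by Lemma 2.3.

*Continuity.* Let $\gamma_n\Rightarrow\mathrm{id}$ in $\mathcal D$. By (5), we may assume support in $[0,1]$. Suppose that, along a subsequence, $U(\gamma_n)$ stays outside a closed neighbourhood of $1$. Choose $h_n\to0$ so small that $U(\beta_{h_n}\gamma_n)$ also lies outside it. The uniform bounds of Lemma 5.2 give $\beta_{h_n}\gamma_n\Rightarrow\mathrm{id}$, contradicting Proposition 5.1.

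The group $\mathrm{Diff}^+(S^1)$ is metrizable, and $C^\infty$ convergence implies $\Rightarrow$. So the restriction of $U$ to $\mathrm{Diff}^+(S^1)$ is strongly continuous. ∎

## 6. Proof of Theorem B

Parts 1–3 follow from Theorems A and W.

In part 4, conditions (b) and (c) are the same for $\mathcal A$ and $\mathcal A^d$. We may therefore assume that $\mathcal A$ is strongly additive. Theorems A and W then give (a)⇔(b). If (a) holds, Theorem W provides a local representation of $G$, and the operator $u$ in the proof of Proposition 3.2 gives (c).

Assume (c), and let $Y\ne0$ belong to the intersection. We prove (M).

For $s>0$, define a representation of the algebraic tensor product $\mathcal A(-\infty,0)\odot\mathcal A(0,\infty)$ by
$$\pi_s(x\otimes y)=x\,T(s)yT(-s).$$
By strong additivity it generates the factor $\mathcal M_s=\mathcal A((0,s)')$. For $s>|b|+|t|$, locality gives $Y\pi_s(\cdot)=\pi_{s+t}(\cdot)Y$. Factor representations with a nonzero intertwiner are quasi-equivalent, so $\pi_s\approx\pi_{s+t}$ for all these $s$.

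By dilation covariance, $\pi_s\approx\pi_{s'}$ implies $\pi_{\lambda s}\approx\pi_{\lambda s'}$. Thus $\{\lambda>0:\pi_\lambda\approx\pi_1\}$ is a multiplicative group. It contains the nondegenerate interval of ratios $(s+t)/s$, so it is all of $\mathbb R_+$.

Compose $\operatorname{Ad}D(e^r):\mathcal M_1\to\mathcal M_{e^r}$ with the normal isomorphism carrying $\pi_{e^r}$ to $\pi_1$. This gives an automorphism $\alpha_r$ of $\mathcal M_1$. It acts as dilation by $e^r$ about $0$ on $\mathcal A(-\infty,0)$, and as dilation by $e^r$ about $1$ on $\mathcal A(1,\infty)$. These two algebras generate $\mathcal M_1$, so $\alpha$ is a one-parameter group. By the Bisognano–Wichmann property, $\alpha_{2\pi s}$ restricts to their vacuum modular automorphisms at parameters $s$ and $-s$, respectively.

The orbit $r\mapsto\alpha_r(x)$ is strongly continuous for $x$ in the range of $\pi_1$. By separability and Kaplansky's theorem, it is σ-weakly measurable for every $x\in\mathcal M_1$. A weakly measurable one-parameter isometry group of a separable Banach space is strongly continuous. Applying this to the predual shows that $\alpha$ is continuous. Thus (M) holds, and part 1 gives (a). ∎

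The passage to the dual in part 4 is necessary. The derivative nets of the $U(1)$-current are not conformal, although their dual is [W, §§2.4–2.5]. Condition (c) is also not automatic, because there are strongly additive nets that are not conformal [CW].

## 7. Proof of Theorem C

Let $\mathcal F$ be the $U(1)$-current net, with current $j$ and stress-energy tensor $\Theta^0$ of central charge $1$. It is strongly additive.

We use the following realization, due to Buchholz and Schulz-Mirbach ([BS, §4]; see [T, §3.2]). For $c>1$ there is a real $\kappa\ne0$ such that the fields
$$\Theta^\kappa(k)=\Theta^0(k)+\kappa j(k'),\qquad k\in C_c^\infty(\mathbb R,\mathbb R),$$
generate a translation and dilation covariant family $\mathcal N(I)\subset\mathcal F(I)$ on $\mathbb R$. The projection $e$ onto $\overline{\mathcal N(I)\Omega}$ is independent of $I$. The restriction of $\mathcal N$ to the range of $e$ is $\mathrm{Vir}_c|_{\mathbb R}$.

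Let $\mathcal B=\mathrm{Vir}_c^d$, acting on the range of $e$. By Theorem B it is conformal. Denote its stress-energy tensor by $\Theta^d$ and its central charge by $c_d$. In this section, $H(I)$ and $\mathcal H_h$ refer to $\mathcal B$.

Embed $C_c^\infty(\mathbb R,\mathbb R)$ in $\mathcal E=L^2(\mathbb R_+,dp/p)$ by $\rho\mapsto p\hat\rho(p)$. The derivatives $k'$ form a dense real subspace. Translations and the dilations $\rho\mapsto\rho(\cdot/\lambda)$ act irreducibly on $\mathcal E$. The two-point functions give
$$\|j(\rho)\Omega\|^2=\mathrm{const}\cdot\|\rho\|_{\mathcal E}^2,\qquad\|\Theta^0(k)\Omega\|^2=n(k),$$
$$\|\Theta^\kappa(k)\Omega\|^2=c\,n(k),\qquad\|\Theta^d(k)\Omega\|^2=c_d\,n(k),$$
where $n(k)$ is a fixed positive multiple of $\|k'\|_{\mathcal E}^2$. Hence
$$\zeta_1(k')=e\,j(k')\Omega,\qquad\zeta_2(k')=e\,\Theta^0(k)\Omega-\Theta^d(k)\Omega$$
extend to bounded real-linear maps from $\mathcal E$ into $\Omega^\perp$. They intertwine translations and dilations. They are in fact complex-linear, since their antilinear parts would carry positive translation spectrum to negative spectrum.

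**Step 1: if $\operatorname{supp}\rho\subset(a,b)$, then $\zeta_i(\rho)\in H(a,b)$.** By translation, assume $a>0$. Put
$$k(x)=\int_{-\infty}^x\rho,\qquad k_R(x)=k(x)-k(x/R).$$
For large $R$, the function $k_R$ has compact support, equals $0$ on $(-\infty,a]$, and equals $1$ on $[b,Ra]$. Moreover, $\|k_R'-\rho\|_{\mathcal E}=\|\rho\|_{\mathcal E}/R$.

Let $\mathcal X$ be the $*$-algebra generated by the $\mathcal N(I)$ with $I$ bounded and $\bar I\cap[a,b]=\emptyset$. By strong additivity of $\mathcal B$, its restriction is strongly dense in $\mathcal B(a,b)'$. Fix $X=X^*\in\mathcal X$ and take $R$ large. Then $X$ commutes with $e^{isj(k_R')}$.

For small $s$, conjugation by either $e^{is\Theta^0(k_R)}$ or $e^{is\Theta^d(k_R)}$ fixes the factors of $X$ to the left of $a$ and translates those to the right of $b$ by $s$. The two resulting vacuum expectations are therefore equal. Differentiating at $s=0$ gives
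$$\operatorname{Im}\langle\zeta_i(k_R'),X\Omega\rangle=0\qquad(i=1,2).$$
Let $R\to\infty$. Then $\zeta_i(\rho)$ lies in the symplectic complement of $H((a,b)')$, which is $H(a,b)$.

**Step 2: each $\zeta_i$ takes values in $\mathcal H_1$.** Let $Q$ be the projection onto $\bigoplus_{h\ge2}\mathcal H_h$. The modular conjugation of a half-circle normalizes the Möbius representation and commutes with $L_0$. So it preserves each $\mathcal H_h$. It follows that $Q$ commutes with the modular objects of every interval, and preserves each $H(I)$.

By Schur's lemma, $(Q\zeta_i)^*Q\zeta_i$ is a scalar $\lambda\ge0$. Take $\rho$ with $\int\rho=1$, and put $\xi=Q\zeta_i(\rho)$. Integration by parts gives
$$\langle\xi,T(t)\xi\rangle=\lambda\int_0^\infty p|\hat\rho(p)|^2e^{itp}\,dp=-\lambda t^{-2}+O(t^{-3}).$$
By Step 1 and Lemma 2.1(b), the left side is $O(t^{-4})$. Hence $\lambda=0$.

**Step 3: $c_d=1$.** For $k\in C_c^\infty(\mathbb R,\mathbb R)$, the vector $\Theta^d(k)\Omega$ lies in $\mathcal H_2$. Step 2 therefore gives
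$$c_d\,n(k)+\|\zeta_2(k')\|^2=\|e\,\Theta^0(k)\Omega\|^2\le n(k).\tag{7}$$
Thus $c_d\le1<c$. On the other hand,
$$\Theta^\kappa(k)\Omega=\Theta^d(k)\Omega+\zeta_2(k')+\kappa\zeta_1(k').$$
Comparing norms shows $\mathcal H_1\ne0$. So there is a nonzero vector with $L_0$-eigenvalue $1$, annihilated by $L_1$. By positivity of energy it is a Virasoro lowest weight vector of weight $1$.

By [FQS], a unitary lowest weight module with central charge below $1$ has central charge $1-6/(m(m+1))$ for an integer $m\ge2$, and weight
$$\frac{((m+1)p-mq)^2-1}{4m(m+1)},\qquad1\le q\le p\le m-1.$$
Weight $1$ would require $(m+1)p-mq=2m+1$. Reducing modulo $m$ forces $p=1$, and then $q=1$, which is not a solution. Hence $c_d=1$.

**Step 4: the half-line algebras agree.** With $c_d=1$, equality holds in (7), so $e$ fixes $\Theta^0(k)\Omega$. It also fixes $\Theta^\kappa(k)\Omega$. Hence it fixes $j(k')\Omega$, and by continuity every $j(\rho)\Omega$.

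The algebra $\mathcal N(0,\infty)$ is dilation invariant. By Takesaki's theorem there is a conditional expectation $E:\mathcal F(0,\infty)\to\mathcal N(0,\infty)$ with $E(x)\Omega=ex\Omega$. Let $\rho$ be supported in $(0,\infty)$, and let $x_n$ be the bounded spectral truncations of $j(\rho)$. For $y\in\mathcal F(-\infty,0)$,
$$E(x_n)y\Omega=y\,e\,x_n\Omega\longrightarrow y\,j(\rho)\Omega=j(\rho)y\Omega.$$

The space $\mathcal F(-\infty,0)\Omega$ contains a core for the conformal Hamiltonian of $\mathcal F$ [W, Theorem 2.1.3]. By the linear energy bound for the current [BS], it is a core for $j(\rho)$. So the self-adjoint operators $E(x_n)$ converge to $j(\rho)$ in the strong resolvent sense, and $e^{ij(\rho)}\in\mathcal N(0,\infty)$.

Therefore $\mathcal N(0,\infty)=\mathcal F(0,\infty)$ and $e=1$. Translating and taking commutants, we see that $\mathcal B$ and $\mathcal F$ have the same half-line algebras. Both are strongly additive and have the same vacuum, so they coincide. ∎

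## References

[BS] D. Buchholz, H. Schulz-Mirbach, *Haag duality in conformal quantum field theory*, Rev. Math. Phys. 2 (1990).

[CDIT] S. Carpi, S. Del Vecchio, S. Iovieno, Y. Tanimoto, *Positive energy representations of Sobolev diffeomorphism groups of the circle*, arXiv:1808.02384.

[CW] S. Carpi, M. Weiner, *On the uniqueness of diffeomorphism symmetry in conformal field theory*, Commun. Math. Phys. 258 (2005).

[DIT] S. Del Vecchio, S. Iovieno, Y. Tanimoto, *Solitons and nonsmooth diffeomorphisms in conformal nets*, arXiv:1811.04501.

[FJ] K. Fredenhagen, M. Jörß, *Conformal Haag–Kastler nets, pointlike localized fields and the existence of operator product expansions*, Commun. Math. Phys. 176 (1996).

[FQS] D. Friedan, Z. Qiu, S. Shenker, *Details of the non-unitarity proof for highest weight representations of the Virasoro algebra*, Commun. Math. Phys. 107 (1986).

[GLW] D. Guido, R. Longo, H.-W. Wiesbrock, *Extensions of conformal nets and superselection structures*, Commun. Math. Phys. 192 (1998).

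[KLM] Y. Kawahigashi, R. Longo, M. Müger, *Multi-interval subfactors and modularity of representations in conformal field theory*, Commun. Math. Phys. 219 (2001).

[MTW] V. Morinelli, Y. Tanimoto, M. Weiner, *Conformal covariance and the split property*, Commun. Math. Phys. 357 (2018).

[T] Y. Tanimoto, *Ground state representations of some non-rational conformal nets*, arXiv:1807.11723.

[W] M. Weiner, *Conformal covariance and related properties of chiral QFT*, PhD thesis, Università di Roma "Tor Vergata" (2005), arXiv:math/0703336.
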